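\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\def\ee{\mathrm{e}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\cC{\mathcal{C}}
\def\cU{\mathcal{U}}
\def\cP{\mathcal{P}}
\def\cA{\mathcal{A}}
\def\bv{\mathbf{v}}
\def\eps{\epsilon}

\title{Can a planet escape from a circular orbit?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Herman asked in 1998 whether, for small planetary masses $\rho m_1,\dots,\rho m_n$, every neighbourhood of circular coplanar motions contains wandering domains. We prove that it does for $n\ge5$ planets, for arbitrary radii, arbitrary $m_1,\dots,m_{n-1}$ and all small $\rho$. There is one restriction: the ratio $m_n$ of the outer planet must lie below a threshold, which depends on the neighbourhood but not on $\rho$.

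Along the orbits we construct, the eccentricity of the outer planet grows until its ellipse crosses that of its neighbour, and close encounters then eject it. This takes a time of order $1/\rho$, which is optimal. By Nekhoroshev theory, ejection on this time scale is impossible without some restriction of this kind.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Stability in measure, instability in topology}

Let $n$ planets of masses $\rho m_1,\dots,\rho m_n$ revolve around a Sun of mass $1$. When $\rho$ is small, quasiperiodic motions fill a set of positive measure near circular coplanar motions \cite{Arnold63,Fejoz,CP}. Their tori do not separate the energy levels, and Arnold expected other orbits to drift away \cite{Arnold64}. Herman turned this expectation into a precise question. Call a nonempty open subset of the phase space a \emph{wandering domain} if no solution starting in it belongs to it at any time $t\ge1$.

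\begin{conjecture}[Herman \cite{Herman}, in the form given in \cite{CFG1}]\label{conj}
Fix circular coplanar motions with distinct radii and the same direction. Every neighbourhood of them contains wandering domains when $\rho$ is small.
\end{conjecture}

Clarke, Fejoz and Guardia proved Arnold diffusion in the planetary four-body problem \cite{CFG1}. Their planets are widely separated, and two of them are highly inclined. They deduced a weak form of Conjecture~\ref{conj}, which concerns non-recurrent orbits of the truncated secular system. In \cite{CFG2} they also made a semimajor axis drift, in a regime where the ratios of the axes degenerate as $\rho\to0$.

Other analytic proofs of diffusion take place near parabolic motions \cite{DKRS,GP}. The results of \cite{FGKR,CG} rely on computers. Escape after temporary capture is classical \cite{Alekseev}, and chains of close encounters are well understood \cite{BM,Bolotin,GLS}, but such orbits start far from circular ones. We know of no published proof that an orbit starting near circular coplanar motions with given radii can escape, or even reach orbit crossing, for all small $\rho$.

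Astronomers have nevertheless long known a scenario. Chaos pumps the eccentricity of a light planet, orbits cross, and close encounters follow \cite{Laskar}. The present paper turns this scenario into a theorem.

\subsection{Main result}

Fix the centre of mass of the $n+1$ bodies in $\mathbb R^3$. Given $0<a_1^0<\dots<a_n^0$ and $\eta>0$, let $\cU_\eta$ be the set of states whose osculating semimajor axes satisfy $|a_j-a_j^0|<\eta$, and whose eccentricities and inclinations are all less than $\eta$.

\begin{theorem}[Main result]\label{main}
Let $n\ge5$. Fix arbitrary radii $a_1^0<\dots<a_n^0$, arbitrary $m_1,\dots,m_{n-1}>0$, and $\eta>0$. There is $\kappa_0>0$ such that, for every $m_n\in(0,\kappa_0)$ and every sufficiently small $\rho>0$, the set $\cU_\eta$ contains a wandering domain.

Along all solutions starting in this domain, planet $n$ is on a hyperbolic orbit at some time $t_0\le C/\rho$. From then on the diameter of the system is at least $c(t-t_0)$, as long as the solution exists. The constants $C,c>0$ do not depend on $\rho$.
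\end{theorem}

We add four comments.
\begin{enumerate}
\item The scaling is that of Conjecture~\ref{conj}: radii and mass ratios stay fixed while $\rho\to0$. The first $n-1$ planets satisfy no condition of hierarchy, genericity or non-resonance. They could have the radii and mass ratios of the eight planets of the Solar System.

\item Theorem~\ref{main} is not the whole conjecture. We prove nothing for $n\le4$, nor when $m_n$ is fixed and $\eta\to0$. The latter case has a different nature. The angular momentum deficit then keeps the ellipses apart \cite{LP}, and the semimajor axes are stable for a time exponentially long in a power of $1/\rho$ \cite{Niederman}. So the time estimate of the theorem would be false there.

\item The order $1/\rho$ is optimal, since separated ellipses change at speed $O(\rho)$.

\item The set $\cU_\eta$ also contains solutions along which planets $n-1$ and $n$ collide (see the proof of Lemma~\ref{scatter}).
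\end{enumerate}

\subsection{Main ideas of the proof of Theorem \ref{main}}

The final conditions are open, so it is enough to construct one planar orbit. There are four stages.
\begin{enumerate}
\item Three inner planets are put in mean motion resonance (Sections~\ref{s:av} and~\ref{s:frozen}). Their resonant angles carry a horseshoe, and the choice of symbols acts as a very small control on the ellipses. This principle is due to Br\"annstr\"om and Gelfreich \cite{BG}.

\item The control can bring the outer ellipse into contact with its neighbour (Section~\ref{s:drift}). Conservation of volume lets us reverse the controlled flows, in the spirit of \cite{GdlLS}; see \cite{Paradela} for another use of control theory in this context. The main new point is the exclusion of invariant barriers. A barrier would force the secular interaction to be a kernel of finite rank, and this contradicts the signs of its coefficients.

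\item Averaging fails as the ellipses become tangent. In Section~\ref{s:tangent} we follow a family of orbits through this layer, and select those which have a close encounter.

\item A finite chain of encounters makes the outer orbit hyperbolic (Section~\ref{s:chain}). A convex function borrowed from scattering theory \cite{Graf,Yafaev} shows that the system never returns (Section~\ref{s:end}).
\end{enumerate}

\section{The perturbing function and the averaging procedure}\label{s:av}

In this section we collect the properties of the perturbing function that we need, choose the semimajor axes, and average.

\subsection{Setting up the problem}

Until Section~\ref{s:end}, motions take place in $\mathbb R^2=\mathbb C$. Put $N=n-1$ and $\kappa=m_n$. We may assume that $\eta$ is small. With heliocentric positions $q_j$ and barycentric momenta $\rho p_j$, the Hamiltonian is $K+\rho f$, where
\[
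K=\sum_j\Big(\frac{|p_j|^2}{2m_j}-\frac{m_j}{|q_j|}\Big),\qquad
f=\frac12\Big|\sum_jp_j\Big|^2-\sum_{i<j}\frac{m_im_j}{|q_i-q_j|}.
\]
The Keplerian part $K=\sum K_j(L_j)$ is a strictly concave function of the actions $L_j=m_j\sqrt{a_j}$. The conjugate angles are the mean longitudes $\lambda_j$, with frequencies $\nu_j=a_j^{-3/2}$. The ellipses are described by $z_j=e_j\ee^{i\varpi_j}$, and we write
\[
z=(z_1,\dots,z_N),\qquad w=z_n=e\,\ee^{i\varpi}.
\]
Let $W(z)$ be the average over the $\lambda_j$ of $-\sum_{i<j\le N}m_im_j/|q_i-q_j|$. Let $W_j(z_j,w)$ be the average of $-m_j/|q_j-q_n|$. We write $X_F$ for the Hamiltonian field of $F$ on the space of ellipses with given axes; for the variable $w$ it is computed with unit mass.

\subsection{Three properties of the perturbing function}

Suppose that $A\nu_i=B\nu_j$ with $2\le A<B$ coprime. The \emph{order} of this resonance is $q=B-A$. By rotational invariance, the coefficient of $\ee^{il(A\lambda_i-B\lambda_j)}$ in $f$ has order $|l|q$ in the eccentricities. For $l=1$, its part of degree $q$ is a holomorphic homogeneous polynomial $P(z_i,z_j)$.

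\begin{lemma}\label{coef}
\begin{enumerate}[(a)]
\item The polynomial $P$ is not zero.
\item Let $e>0$, $a_n(1-e)>a_j$ and $l\ge1$. In the Taylor series of $W_j$ at $z_j=0$, the coefficient of $(z_j\ee^{-i\varpi})^l$ is nonzero and has the sign of $(-1)^{l+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|q_i|<|q_j|$ we have
\[
\frac1{|q_i-q_j|}=\sum_{r,s\ge0}c_rc_s\,\frac{q_i^{\,r}\,\bar q_i^{\,s}}{q_j^{\,r+1/2}\,\bar q_j^{\,s+1/2}},\qquad c_r=4^{-r}\binom{2r}r>0.
\]
To extract the terms which are holomorphic in the eccentricity $z$ of one planet, complexify its motion and set $\bar z=0$. If $\zeta$ is the exponential of $i$ times the eccentric longitude and $y=z/2\zeta$, then
\[
q=a\zeta(1-y)^2,\qquad \bar q=a/\zeta,\qquad \ee^{i\lambda}=\zeta\ee^y,\qquad d\lambda=(1-y)\,d\zeta/i\zeta.
\]
(a) Take $z_i=0$. The term $p_i\cdot p_j$ does not contribute, since $A\ge2$. In the series only the terms with $r-s=A$ contribute. Each gives $z_j^q$ times a positive multiple of the coefficient of $y^q$ in $(1-y)^{-2r}\ee^{By}$, and this coefficient is positive.

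(b) Only the terms with $r-s=l$ contribute. The inner average is $z_j^l$ times a positive multiple of the coefficient of $y^l$ in $(1-y)^{2r+1}$, which has the sign $(-1)^l$. The outer average is $\ee^{-il\varpi}$ times a positive multiple of $\int_0^{2\pi}(1+e\cos t)^{r+s-1}\cos lt\,dt$. This integral is nonnegative, and it is positive for $s\ge1$.
\end{proof}

From now on $z$ is small. When the $n$-th ellipse surrounds the $N$-th, let $D$ be the distance between them.

\begin{lemma}\label{tang}
The function $D$ extends analytically across $D=0$, with $\partial_eD<0$. Near $D=0$ we have $W_N=W'+\sqrt D\,W''$, where $W'$ and $W''$ are analytic and rotation invariant, and $W''\ne0$.
\end{lemma}

\begin{proof}
In polar coordinates, the difference of the inverse radii of two confocal ellipses is a trigonometric polynomial of degree one. So a tangency is unique and quadratic. Let $b$ be the signed distance from $q_N$ to the outer ellipse. By the Morse lemma there are analytic coordinates $(x,\phi)$ on the torus of longitudes, near the point of tangency, in which $|q_N-q_n|^2=x^2+b^2$ and $b=D+\phi^2$. It remains to apply two elementary formulas. For analytic $g$,
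\begin{equation}\label{log}
\int_{-c}^c\frac{g(x)\,dx}{\sqrt{x^2+b^2}}=g_1\log|b|+g_2,\qquad
\int_{-c}^cg(\phi)\log(D+\phi^2)\,d\phi=g_3\sqrt D+g_4,
\end{equation}
where the $g_i$ are analytic, $g_1=-2g(0)$ at $b=0$, and $g_3=2\pi g(0)$ at $D=0$.
\end{proof}

Thus, under the secular flow, $\dot\varpi$ blows up like $D^{-1/2}$. On the other hand $\dot D$ is an analytic function of $\sqrt D$, because $\{D,\sqrt D\}=0$.

The quadratic part of $-W$ is the Laplace--Lagrange form \cite{MD}
\[
\sum_{i<j\le N}m_im_j\big(\alpha_{ij}(|z_i|^2+|z_j|^2)-2\beta_{ij}\,\mathrm{Re}\,z_i\bar z_j\big),\qquad
(\alpha_{ij},\beta_{ij})=\frac{a_i}{8a_j^2}\big(b^{(1)}_{3/2},b^{(2)}_{3/2}\big)\Big(\frac{a_i}{a_j}\Big),
\]
with $\alpha_{ij}>\beta_{ij}>0$. Let $\Gamma=\sum_{j\le N}L_j\big(1-\sqrt{1-e_j^2}\big)$. By the Perron--Frobenius theorem, the lowest eigenvalue of this form relative to the quadratic part of $\Gamma$ is simple. Its unit eigenvector $u$ has positive entries and is analytic in the axes.

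\begin{lemma}\label{perron}
For $j\le N-2$, the ratio $u_{N-1}/u_j$ is a nonconstant function of $a_N$.
\end{lemma}

\begin{proof}
As $s\to1$,
\[
\big(b^{(1)}_{3/2}-b^{(2)}_{3/2}\big)(s)=\frac1\pi\int_{-\pi}^{\pi}\frac{(\cos t-\cos2t)\,dt}{(1-2s\cos t+s^2)^{3/2}}\longrightarrow+\infty.
\]
Let $a_N$ decrease to $a_{N-1}$. The lowest eigenvalue stays bounded, as we see by testing the form on the first basis vector. Hence $u_{N-1},u_N\to0$. For $j\le N-2$, the $j$-th eigenvalue equation gives $u_j\ge c\max_iu_i$. So the positive ratio $u_{N-1}/u_j$ tends to $0$.
\end{proof}

\subsection{Choice of the semimajor axes}

We call $N-3$, $N-2$, $N-1$ the \emph{driving planets}. We say that the axes are \emph{admissible} if the following conditions hold.
\begin{enumerate}[(i)]
\item The pairs $(N-2,N-1)$ and $(N-3,N-1)$ are resonant, with orders $3\le q<q'$ and polynomials $P$, $P'$. The induced resonance of $(N-3,N-2)$ has order greater than $q'$.
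\item $P(u)\ne0$ and $P'(u)\ne0$.
\item The vector $(\nu_1,\dots,\nu_{N-4},\nu_{N-1},\nu_N)$ is Diophantine, and $\nu_N/\nu_n$ is rational.
\end{enumerate}
First choose axes $a^1$ close to $a^0$ with $\nu_{N-2}/\nu_{N-1}=B/A$, where $A$ is large, and with $P(u)\ne0$. This is possible by Lemmas~\ref{coef} and~\ref{perron}.

Then $a^1$ is a limit of admissible axes with the same $q$ and $P$, and with $q'\to\infty$. Indeed, take $\nu_{N-3}/\nu_{N-1}=B'/A'$ with $A',B'$ large primes. The third order is then $AB'-A'B$, which exceeds $q'=B'-A'$ because $A$ is large. Conditions (ii) and (iii) are obtained by moving the axes of the other planets, again by Lemma~\ref{perron}. The size of $q'$ will be fixed in Section~\ref{s:drift}. We write $\nu^*$ for the admissible frequencies.

\subsection{The averaged equations}

Let $\Lambda\subset\mathbb Z^n$ be the rank two lattice of resonances among the driving planets. Take a basis $k^1,k^2$, where $k^1$ is the resonance of order $q$, and put $\theta_i=k^i\cdot\lambda$. We keep the admissible axes for the first $N$ planets, and detune the last one:
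\begin{equation}\label{detune}
\Omega:=\nu_N-\frac{\nu_N^*}{\nu_n^*}\,\nu_n=\pm\sigma v,\qquad v=\rho^{2/5},\qquad \sigma\in[1,2].
\end{equation}
The sign is chosen in Section~\ref{s:tangent}. Let $L^0$ be the corresponding actions.

We use the averaging theorem of \cite{Poschel}, in the version with secular variables of \cite[Appendix A]{BCV}. Suppose that $f$ is analytic, that $|k\cdot\nu|\ge\alpha$ on a complex ball $|L-L^0|\le r$ for all $k\notin\Lambda$ with $|k|\le\mathsf K$, and that $\rho\mathsf K/\alpha r$ is small. Then there is a symplectic transformation which moves $L$ by $O(\rho/\alpha)$ and the other variables by $O(\rho/\alpha r)$, and which turns the Hamiltonian into
\[
K+\rho\big(\bar f+g\big)+O(\rho\,\ee^{-c\mathsf K}),\qquad g=O(\rho/\alpha r).
\]
Here $\bar f$ is the sum of the harmonics of $f$ in $\Lambda$, and $g$ also contains only such harmonics.

By (iii) and \eqref{detune} we may take $r=\rho^{9/20}$, $\mathsf K=\log^2\rho$ and $\alpha=cv$. Up to a function of $L$,
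\[
\bar f=W(z)+V(\theta,z)+\kappa\sum_{j\le N}W_j(z_j,w),
\]
where $V$ has zero mean in $\theta$ and depends only on the driving ellipses. For times $O(1/\rho)$ we have $L=L^0+\sqrt\rho\,(I_1k^1+I_2k^2)+O(\rho^3)$. Define the \emph{frozen Hamiltonian}
\[
F_z(\theta,I)=\tfrac12Q(I)+V(\theta,z)+W(z),
\]
where $Q$ is the Hessian of $K$ restricted to $\Lambda$. In the time $\sqrt\rho\,t$, the variables $(\theta,I)$ obey the equations of $F_z$ up to $o(1)$, and
\begin{equation}\label{slow}
F_z=\text{const}+o(1),\qquad z'=\sqrt\rho\,\big(X_{W+V}+o(1)\big),\qquad w'=\sqrt\rho\,\big(X_{\sum W_j}+o(1)\big).
\end{equation}
Here $o(1)$ refers to the limit $\rho\to0$ followed by $\kappa\to0$. These equations hold for times $O(1/\rho)$, as long as $(z,w)$ stays in a compact subset of $\{D>0\}$.

\section{Analysis of the frozen system}\label{s:frozen}

We now find a horseshoe for $F_z$ and show that it can steer the ellipses. Let $R$ be the generator of the simultaneous rotation of all ellipses. We write $z=\eps\hat z$.

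\begin{proposition}\label{guide}
Let $M\ge1$, and let the axes be admissible with $q'>(M+1)q$. For small $\eps>0$ there are an energy $h$, a point $z_0=\eps(u+o(1))$, and rotation invariant neighbourhoods $\cD'\subset\cD$ of $z_0$ in its level set of $\Gamma$, with the following properties.

For $z\in\cD$, the level $F_z=h$ contains a horseshoe, with periodic orbits $c_k$ of periods $T_k$ ($k=0$ or $k$ large). The averages $X_k$ of $X_{W+V}$ over $c_k$ satisfy:
\begin{enumerate}[(a)]
\item $X_k$ commutes with $R$, and preserves a smooth volume and an open set $\cD_k$ with $\cD'\subset\cD_k\Subset\cD$.
\item The fields $T_k(X_k-X_0)$ move only the driving ellipses, and converge pointwise to a smooth field $Z$.
\item $X_0(z_0)=g_*R(z_0)$ for some $g_*\in\mathbb R$. As $\eps\to0$, in the variable $\hat z$, the $1$-jet of $X_0$ at $z_0$ tends to that of the Laplace--Lagrange field at $u$. The $M$-jet of a suitable constant multiple of $Z$ tends to that of the Hamiltonian field of $|P|^{1/2}$.
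\end{enumerate}
\end{proposition}

\begin{proof}
Let $k'\in\Lambda$ be the resonance of order $q'$ and let $\mu=\eps^{q'-q}$. By (i), $V=\eps^q\big(V_1(\theta_1)+\mu V_2(\theta)\big)$, where
\[
V_1=2\,\mathrm{Re}\big(P(\hat z)\ee^{i\theta_1}\big)+O(\eps),\qquad
V_2=2\,\mathrm{Re}\big(P'(\hat z)\ee^{ik'\cdot\lambda}\big)+O(\eps).
\]
After scaling $I$ and time, we must study $\frac12Q+V_1+\mu V_2$ at the energy $E=\eps^{-q}(h-W(z))$. We treat $\hat z$, $E$, $\eps$ and $\mu$ as independent parameters.

For $\mu=0$ this system is the product of a pendulum and a rotator. It has a hyperbolic periodic orbit $c_0$, on which $\dot\theta_2=\omega$ is determined by $E$. Along a separatrix,
\[
k'\cdot\lambda=\alpha'\theta_1(t)+r\omega t+\varphi,\qquad \alpha'=Q(k^1,k')/Q(k^1,k^1),
\]
where $r\ne0$ is the second coordinate of $k'$. We have $\alpha'\ne0$, because $k^1$ and $k'$ have exactly one planet in common. At $\eps=0$, the Melnikov function of the pendulum energy is therefore a sinusoid in $\varphi$, whose amplitude is a nonzero multiple of
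\[
|P'(\hat z)|\,\Big|\int_{\mathbb R}\dot\theta_1(t)\,\ee^{i\alpha'\theta_1(t)}\,\ee^{ir\omega t}\,dt\Big|.
\]
The integral is the Fourier transform of a nonzero integrable function. So we can fix $\omega\ne0$, and the corresponding $E_0$, for which it does not vanish at $\hat z=u$. By Melnikov's theorem \cite{HM}, for $(\hat z,E)$ near $(u,E_0)$ and small $\eps,\mu>0$, the orbit $c_0$ has a transverse homoclinic orbit. It depends smoothly on the parameters up to $\mu=0$.

Fix the action $\oint I\,d\theta$ of $c_0$ at the value given by $(u,E_0)$. The energy $F_z$ of $c_0$ is then $W(z)+O(\eps^q)$, in the $C^2$ sense with respect to $\hat z$. Since $q\ge3$, it has a nondegenerate extremum modulo rotations on the level set of $\Gamma$, at a point $z_0=\eps(u+o(1))$. Let $h$ be its value there. At the fixed energy $h$, the action $J_0(z)$ of $c_0$ has a strict extremum along the circle through $z_0$.

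The Birkhoff--Smale theorem gives a horseshoe for $z$ near $z_0$. Rotating $z$ only translates $\theta$, so this extends to a neighbourhood $\cD$ of the circle. Let $c_k$ be the periodic orbit which turns $k$ times near $c_0$ and makes one homoclinic excursion, and let $J_k$ be its action.

The first variation of the action at fixed energy gives $T_kX_k=-X_{J_k}$. So $X_k$ preserves $J_k$, $\Gamma$, and the Liouville volume multiplied by $T_k$. Since $J_k/k\to J_0$ uniformly, (a) follows. At $z_0$ the differential of $J_0$ is proportional to that of $\Gamma$, so $X_0(z_0)$ is a multiple of $R(z_0)$.

The field $T_k(X_k-X_0)$ is the integral of $X_V-\langle X_V\rangle_{c_0}$ along $c_k$. It converges to the same integral along the homoclinic orbit, summed over successive returns to a section of $c_0$. This series converges exponentially with all its derivatives, which proves (b).

For $\mu=0$, neither $\langle X_V\rangle_{c_0}$ nor $Z$ depends on $E$. In that case $Z$ is, up to sign, the Hamiltonian field of the action of the separatrix, which is proportional to $|P|^{1/2}+O(\eps)$. For $\mu>0$ the relative corrections are $O(\mu)$. When we substitute $E=\eps^{-q}(h-W(\eps\hat z))$, each derivative in $\hat z$ costs at most a factor $\eps^{-q}$. Since $\mu\eps^{-Mq}\to0$ and $q\ge3$, we obtain (c).
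\end{proof}

Extend the fields $X_k$ to
\[
\cM=\{(z,w):z\in\cD,\ D>0\}
\]
by adding the equation $\dot w=X_{\sum W_j}$. Extend $Z$ by $\dot w=0$. A \emph{broken trajectory} is a finite concatenation of forward arcs of the $X_k$ in $\cM$.

The next lemma is a version, for paths, of the theorem of \cite{BG}. Consider a broken trajectory whose last arc follows $X_0$ and reaches $D=0$ with $\dot D<0$. Keep its switching times and its initial $z$, and let its initial $w$ vary along a short path with parameter $\tau$.

\begin{lemma}\label{shadow}
Fix $\delta>0$. There is a continuous family of initial conditions satisfying \eqref{detune} up to $o(v)$, indexed by $(\xi,\sigma,\tau)$ in a cube, with the following property. Every path joining the faces $\xi=0$ and $\xi=1$ contains a point whose solution follows the broken trajectory $\tau$ until $D=\delta$, in the time $\rho t$ and up to $o(1)$.
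\end{lemma}

\begin{proof}
The horseshoe is given by a rectangle in a section of $c_0$ and two transition maps: one turn near $c_0$, and one excursion. Call a path \emph{horizontal} if it joins the two exit sides of the rectangle. For each of the two maps, every horizontal path has a subpath whose image is horizontal. This property survives $C^0$-small perturbations \cite{ZG}. By \eqref{slow} it therefore holds for the projection of the true flow to $(\theta,I)$.

Let $\xi$ parametrise a horizontal segment at the energy $h$. To an arc of $X_k$ of duration $s$, associate the word of $c_k$ repeated $\lfloor\rho^{-1/2}\int_0^sT_k^{-1}\rfloor$ times. This does not depend on $\tau$, because the motion of $z$ does not depend on $w$. Successive extraction of subpaths gives a solution which realises the concatenated word, or realises it until $D=\delta$.

In the frozen system an itinerary determines a single orbit. By compactness, the solution is thus $o(1)$-close to $c_k(z)$ during each block, except for a negligible fraction of the time. Averaging \eqref{slow} and applying Gronwall's lemma gives the result. The same estimate shows inductively that $z$ stays near $\cD$ throughout the construction.
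\end{proof}

\section{Drift of the outer ellipse}\label{s:drift}

This section deals only with the fields $X_k$. Its result is the following.

\begin{proposition}\label{reach}
For suitable admissible axes near $a^1$ and small $\eps$, there is a broken trajectory which starts with $e<\eta$ and whose last arc follows $X_0$ and reaches $D=0$ with $\dot D<0$.
\end{proposition}

\subsection{The fibre over the relative equilibrium}

The field $X=X_0-g_*R$ is tangent to the fibre $\{z=z_0\}$, and is Hamiltonian there. We work in the part $e\ge\eta/2$ of this fibre. Away from $D=0$,
\begin{equation}\label{fibre}
X=\big(g(e)-g_*+O(\eps)\big)\partial_\varpi+\big(\eps\,\beta(e)\sin\varpi+o(\eps)\big)\partial_e .
\end{equation}
We have $\beta(e)\ne0$, by Lemma~\ref{coef}(b) with $l=1$ and the positivity of $u$. By Lemma~\ref{tang}, $|g(e)|\to\infty$ at the crossing.

The \emph{resonant zone} is the set where $|g(e)-g_*|\le\eta_0$. It lies away from $D=0$. By an \emph{orbit} of the family $\{X_0,Z,R\}$ we mean a set swept out from one point by compositions of their flows, in both directions of time, over $\cD'$. By Sussmann's theorem \cite{Sussmann}, orbits are immersed submanifolds. Their tangent spaces are invariant under the flows, and contain the fields and their brackets.

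Call a point of the fibre \emph{good} if the tangent space of its orbit contains the $w$-plane. The three fields project to fields on the $z$-space. Hence the orbit of a good point contains a neighbourhood of this point in the fibre.

\begin{lemma}\label{zone}
There is $\eta_0>0$, uniform for axes near $a^1$, such that for small $\eps$ the points of the resonant zone with $\varpi=\pi/2$ are good.
\end{lemma}

\begin{proof}
Let $\mathbf L$ be the linearisation at $z_0$ of the $\hat z$-component of $X$. It annihilates $R$. Modulo $R$, its eigenvalues tend to $\pm i$ times the differences between the other Laplace--Lagrange frequencies and the lowest one, so they stay away from $0$. Let $\chi$ be its characteristic polynomial modulo $R$.

Normalise $Z$ as in Proposition~\ref{guide}(c). Then $\chi(\mathbf L)Z=\zeta R$ at $z_0$. The number $\zeta$ has a nonzero limit. Indeed, the component of $X_{|P|^{1/2}}(u)$ along $R$ in the eigenbasis is proportional to the radial derivative of $|P|^{1/2}$, which is nonzero by homogeneity.

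Along the fibre, the bracket with $X$ acts on a field $(Y^z,Y^w)$ by
\[
(Y^z,Y^w)\longmapsto\big(-\mathbf LY^z,\ [X^w,Y^w]-\partial_{\hat z}X^w\,Y^z\big),
\]
and $\partial_{\hat z}X^w=O(\eps)$ with all its $w$-derivatives. Since $Z^w=0$, the vector $R-\zeta^{-1}\chi(-\mathrm{ad}_X)Z$ lies in the $w$-plane and equals $\partial_\varpi+O(\eps)$. By \eqref{fibre}, its determinant with $X$ at $\varpi=\pi/2$ is $\eps\big(\beta(e)+O(\eta_0)+o(1)\big)$. This is nonzero if $\eta_0$ is small.
\end{proof}

Fix this $\eta_0$. The Hamiltonian of $X$ on the fibre is rotation invariant, so it is an analytic function of $e$, $z_0\ee^{-i\varpi}$ and $\bar z_0\ee^{i\varpi}$. Near the crossing the same holds with $\sqrt D$ in place of $e$. Outside the resonant zone, its derivative in $e$ or in $\sqrt D$ does not vanish. By the implicit function theorem, each trajectory of $X$ which meets the complement of the zone lies on a closed curve
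\begin{equation}\label{curve}
\gamma:\quad e=\mathcal G\big(z_0\ee^{-i\varpi},\bar z_0\ee^{i\varpi}\big),
\end{equation}
where $\mathcal G$ belongs to a compact family of analytic germs at the origin. The boundary $D=0$ has the same form.

\subsection{The rank of the interaction}

Let $z(t)$ be the trajectory of $Z$ through $z_0$. Note that $z_N(t)$ is constant.

\begin{lemma}\label{rank}
There is $M$, uniform for axes near $a^1$, such that the following holds if $q'>(M+1)q$ and $\eps$ is small. For every curve \eqref{curve}, the functions
\begin{equation}\label{kernel}
t\longmapsto\frac{d}{d\varpi}\sum_{j<N}W_j\big(z_j(t),\gamma(\varpi)\big),
\end{equation}
with $\varpi$ in any interval, span a space of dimension greater than $2N+1$.
\end{lemma}

\begin{proof}
By analyticity in $\varpi$, if this span is finite dimensional then its complexification contains the Fourier coefficients of \eqref{kernel}. The sum in \eqref{kernel} is analytic in $\eps\ee^{-i\varpi}$ and $\eps\ee^{i\varpi}$. Divide its coefficient of $\ee^{-il\varpi}$ by $\eps^l$, and let $\eps\to0$ with $\mathcal G$ converging. By Proposition~\ref{guide}(c), the $M$-jet in $t$ converges to that of
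\[
\mathcal K_l(t)=R_l\big(x(t)\big)+S_l\big(y(t)\big).
\]
Here $(x(t),y(t))$ is the trajectory of $X_{|P|^{1/2}}$ through $(u_{N-2},u_{N-1})$, which is a nonconstant analytic arc in $\mathbb C^2$. The polynomials $R_l$ and $S_l$ have degree $l$. Their leading coefficients are those of Lemma~\ref{coef}(b), because $\mathcal G$ only affects the terms of lower degree. In particular these two coefficients have the same sign.

We claim that the $\mathcal K_l$ span a space of infinite dimension. Otherwise they satisfy a linear relation, so the arc lies on an irreducible algebraic curve. On the compact normalisation of this curve there is a point where $\max(|x|,|y|)$ has a pole, of some order $p\ge1$. At this point $\mathcal K_l$ has a pole of order exactly $lp$, unless $x/y$ has a finite limit $c$ with $c^l<0$. This exception cannot occur for both $l$ and $2l$. So the orders of the poles are unbounded, which is a contradiction.

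Hence, for some $M$, the matrix $(\mathcal K_l^{(i)}(0))_{i,l\le M}$ has rank greater than $2N+1$. This is an open condition. By compactness one $M$ serves for all $\mathcal G$ and all axes near $a^1$, and the condition persists for small $\eps$.
\end{proof}

We now fix $M$, then admissible axes with $q'>(M+1)q$, and then a small $\eps$.

\begin{lemma}\label{good}
All points of the fibre outside the resonant zone are good.
\end{lemma}

\begin{proof}
At a point which is not good, some covector $(\xi^z,\xi^w)$ with $\xi^w\ne0$ annihilates the orbit. Transporting it by $X$ gives such a covector at each point of an arc of a curve $\gamma$ of the form \eqref{curve}. It annihilates $X$, so $\xi^w$ is conormal to $\gamma$. Thus $\xi^w(X_F)=c\,\frac d{d\varpi}F(\gamma(\varpi))$ for every function $F(w)$, where $c=c(\varpi)\ne0$.

Now transport the covector by the flow $\Psi^t$ of $Z$, which does not move $w$, and evaluate it on $X_0$:
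\[
\xi^z\Big(D\Psi^{-t}X_0^z\big(z(t)\big)\Big)+c\,\frac d{d\varpi}\sum_{j\le N}W_j\big(z_j(t),\gamma(\varpi)\big)=0 .
\]
As a function of $t$, the first term lies in a space of dimension at most $2N$ which does not depend on $\varpi$. The term $j=N$ is constant in $t$. This contradicts Lemma~\ref{rank}.
\end{proof}

\subsection{Proof of Proposition \ref{reach}}

Let $\cR$ be the set of end points of broken trajectories which start with $e<\eta$. It is open and rotation invariant. Assume that the proposition is false. The value of $\dot D$ is the same for all the $X_k$, and is continuous up to $D=0$. So no trajectory of any $X_k$ starting in $\cR$ reaches $D=0$ with $\dot D<0$.

Use $\sqrt D$ as a coordinate near the boundary, and multiply $X_k$ by a positive function equal to $\sqrt D$ there. By Lemma~\ref{tang}, the new field is smooth up to the boundary and preserves a smooth finite volume over $\cD_k$. By Sard's theorem, the trajectories which reach the boundary tangentially form a null set. So almost every point of $\cR$ over $\cD_k$ has a complete forward trajectory.

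The forward flow maps this part of $\cR$ into itself and preserves its finite volume. Therefore almost every such point also has a complete backward trajectory in $\cR$. In particular $\overline\cR$ is invariant over $\cD'$ under each $X_k$, in both directions of time.

A closed set is invariant in both directions under a smooth field if and only if the field is orthogonal to all its exterior normals \cite{Bony}. This condition is linear and passes to pointwise limits. So $\overline\cR$ is invariant under $Z$, and over $\cD'$ it is a union of orbits of $\{X_0,Z,R\}$.

By Lemmas~\ref{zone} and~\ref{good}, the good points include a connected set which contains the ray $\varpi=\pi/2$, $e\ge\eta/2$, and a collar of the boundary $D=0$. This set lies in a single orbit and meets $\cR$. Hence $\overline\cR$ contains $(z(t),w)$ for all small $t$ and all $w$ in the collar.

Suppose that $\dot D\ne0$ at a boundary point over some $z(t)$. Then a nonempty open subset of $\cR$ would leave $\cM$ under $X_0$, in the future or in the past. We have excluded this. So on the curve $\gamma=\{D=0\}$, for all small $t$,
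\[
0=\dot D=\partial_{z_N}D\cdot X_0^{z_N}\big(z(t)\big)+\{D,W'\}+c(\varpi)\frac d{d\varpi}\sum_{j<N}W_j\big(z_j(t),\gamma(\varpi)\big),
\]
with $c\ne0$. The first two terms lie in a fixed space of functions of $t$ of dimension at most $3$. This contradicts Lemma~\ref{rank}. \qed

\section{The passage through the tangency}\label{s:tangent}

Let $(z^\dagger,w^\dagger)$ be the end point of the broken trajectory of Proposition~\ref{reach}. There the last two ellipses are tangent, and $z_N^\dagger\ne0$. In this section we produce true solutions which have a close encounter near the point of tangency.

A \emph{collision state} is a pair $(p,\bv)$, where $p$ is a point of the ellipse $z_N^\dagger$ and $\bv$ is a velocity of planet $n$ at $p$, different from the velocity $\bv_N$ of planet $N$. For two Keplerian motions passing close to each other, we denote by $b$ their signed minimal distance. It is a smooth first integral of the Kepler flow.

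\begin{definition}\label{att}
A collision state is \emph{attained} if the following holds for every given accuracy, when $\kappa$ and then $\rho$ are small enough. There is a path of solutions starting in $\cU_\eta$ such that, at a time $O(1/\rho)$ depending continuously on the solution:
\begin{itemize}
\item the first $N$ ellipses are those of $z^\dagger$, within the given accuracy;
\item planets $N$ and $n$ are in the Keplerian state which precedes the collision by a short fixed time, within the given accuracy;
\item $b$ runs from one end of $[-\rho^{9/10},\rho^{9/10}]$ to the other along the path.
\end{itemize}
\end{definition}

\begin{proposition}\label{first}
The collision state defined by the two tangent ellipses is attained.
\end{proposition}

We work in the layer $D\le\delta$, near $(z^\dagger,w^\dagger)$, assuming that $|\Omega|\asymp v$ and $\nu-\nu^*=O(v)$. These assumptions hold when a solution of Lemma~\ref{shadow} enters the layer, and we shall propagate them by induction. Constants do not depend on $\delta$ or $\rho$. They do not depend on $\kappa$ either, since Newton's equations are regular at $\kappa=0$.

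\subsection{The return map}

Let $\Delta=|q_N-q_n|$, and write $f=f_1+f_2$ with $f_1=p_N\cdot p_n-m_Nm_n/\Delta$. The function $f_2$ is smooth. Let $\bar f_2$ be its time average along the linear flow of frequency $\nu^*$. It does not depend on $\lambda_N$ or $\lambda_n$.

In this section $A$ is the denominator of $\nu_N^*/\nu_n^*$, and $T=2\pi A/\nu_n$. A \emph{step} is an arc along which $\lambda_n$ increases by $2\pi A$, starting from a fixed value opposite to that of the tangency. At the start of a step the two planets are described by
\[
y=(a_N,a_n,z_N,w)\qquad\text{and}\qquad\vartheta=\lambda_N.
\]
We extend functions of $(y,\vartheta)$ along the step as Keplerian first integrals. A Keplerian step fixes $y$ and shifts $\vartheta$ by $T\Omega$. Moreover $\{\Omega,F\}=-\mathfrak q\,\partial_\vartheta F$, where $\mathfrak q(y)\ne0$ by the concavity of $K$.

The planets come close during a step only if $\vartheta$ is near one of $A$ values, which we call \emph{ridges}. Changing $\vartheta$ moves the conjunction along the ellipses. So at a ridge $b$ has a nondegenerate minimum in $\vartheta$, equal to $D$. Away from the ridges we extend $b$ as a smooth positive function.

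Let $S$ be the integral of $f_1$ along the Keplerian step. By \eqref{log}, $S=\cA\log|b|+\mathcal B$, where $\cA,\mathcal B$ are smooth and $\cA\ne0$ at the ridges. Put $\phi=\partial_\vartheta b$, and define at a ridge
\[
\alpha=\partial_\vartheta^2b>0,\qquad \beta=-\cA\,\{\phi,b\},\qquad \bar b=\frac{\rho\beta}{\alpha T\Omega}.
\]
These are functions of $y$, and depend on the choice of the ridge only through a factor $1+O(v)$.

We have $\beta\ne0$. Indeed, on $b=0$ the Hamiltonian flow of $b$ fixes the positions at the collision and rotates the relative velocity. Along this rotation the energy exchanged by the two planets has a nondegenerate critical point when their velocities are parallel. So $0\ne\{\{\Omega,b\},b\}=-\mathfrak q\{\phi,b\}$ at the tangency. We choose the sign in \eqref{detune} so that $\bar b>0$. Then $\bar b\asymp\rho/v=\rho^{3/5}$.

\begin{lemma}\label{step}
Suppose that $|b|\ge\rho^{3/4}$, and let $\ell=1+\big|\log|b|\big|$. A true step is a kick $F\mapsto F^+$, followed by the shift of $\vartheta$ by $T\Omega^+$. For smooth $F(y,\vartheta)$,
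\[
F^+-F=\rho\{F,S\}+O(\rho+\rho^2\ell/b^2),\qquad b^+-b=O(\rho\ell).
\]
After correcting $y$ by a fixed smooth function of the state, of size $O(\rho)$, we have for smooth $F(y)$
\[
F^+-F=\rho\{F,S+T\bar f_2\}+O(\rho v+\rho^2\ell/b^2).
\]
\end{lemma}

\begin{proof}
Let $t_c$ be the time of closest approach, so that $\Delta\asymp|b|+|t-t_c|$. The perturbing acceleration is $O(\rho/\Delta^2)$. So the velocities differ from the Keplerian ones by $O(\rho/|b|)$, and the positions differ by $O(\rho\ell+\rho|t-t_c|/|b|)=O(\rho\ell\Delta/|b|)$. Evaluating $\dot F=\rho\{F,f\}$ on the Keplerian arc thus causes an error $O(\rho^2\ell/|b|\Delta^2)$, whose integral is $O(\rho^2\ell/b^2)$.

The integral of $\{F,f_1\}$ is $\{F,S\}$ up to boundary terms. These are $O(1)$ in general. They are $O(v)$ for $F=F(y)$, because the step is then closed up to $O(v)$. The derivative of $b$ in the momenta vanishes when $\Delta=0$, so $\dot b=O(\rho/\Delta)$, which gives the estimate for $b$.

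Finally, by (iii) the equation $\nu^*\cdot\partial_\lambda\chi=f_2-\bar f_2$ has a smooth solution. Replacing $y$ by $y-\rho\{y,\chi\}$ replaces $f_2$ by $\bar f_2$ in $\dot y$, with an error $O(\rho v+\rho^2/\Delta^2)$.
\end{proof}

\subsection{Regular and final passages}

Since $|\Omega|\asymp v$, the angle $\vartheta$ slowly passes over the successive ridges. The outcome of each passage is decided by
\[
\cE=D-\bar b\log(b/\bar b).
\]
Number the ridges by means of the lift of $\vartheta$. The $k$-th \emph{passage} begins when the solution enters the zone $|\phi|\le\phi_0$ around the $k$-th ridge. Let $\cE_k$ be the value of $\cE$ at that moment.

\begin{lemma}\label{pass}
There is $d>0$ such that the following holds if $\phi_0$, then $\delta$, then $\kappa$ and $\rho$ are small.
\begin{enumerate}[(a)]
\item Call a passage \emph{regular} if $\cE_k\ge(1+d)\bar b$. Such a passage is completed in $O(1/v)$ steps, and $5d\bar b\le\cE_k-\cE_{k+1}\le C\bar b$. Over all consecutive regular passages, $(z,w)$ changes by $O(\sqrt\delta)$ and $\nu$ changes by $O(\sqrt\delta\,v)$.
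\item If the first passage which is not regular has $\cE_k\le(1-d)\bar b$, then along it $b$ decreases by at least $c\rho^{7/10}$ at each step, until $b<\rho^{3/4}$. At that moment $\phi=o(1)$, and the ellipses have changed by $o(1)$ during the passage.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $[F]$ for the increment of $F$ over a step. Note that $\rho|\log\rho|^2\ll v^2\ll\bar b$.

\emph{Increments.} Suppose that $b\ge\bar b/3$ and $\phi^2\le Cb$. Near a ridge $b-D=\phi^2/2\alpha+O(\phi^3)$, so
\[
\{D,S\}=\frac{\beta\phi}{\alpha b}+O(\ell),\qquad \{\phi,S\}=-\frac{\beta+O(\phi)}b+O(\ell).
\]
Lemma~\ref{step} then gives, near a ridge,
\begin{align}
[b]&=T\Omega\phi+O(v^2), \label{db}\\
[\phi]&=\alpha T\Omega\,(1-\bar b/b)+O(v\phi)+o(v), \label{dphi}\\
[\cE]&=O\big(\rho\ell+\rho v/b+\rho^2\ell/b^2+\ell\,|[\bar b]|\big). \label{dE}
\end{align}
In \eqref{dE}, the singular terms $\bar bT\Omega\phi/b$ of $[D]$ and of $\bar b\,[\log b]$ have cancelled.

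For all $\vartheta$ we have $\partial_\vartheta^2S=O(1/b)$, and therefore
\[
[\Omega]=-\rho\mathfrak q\,\partial_\vartheta S+O(\rho v+\rho^2\ell/b^2),\qquad [S]=T\Omega\,\partial_\vartheta S+O(v^2/b).
\]
So the function $\mathcal I=\frac12\Omega^2+\rho\mathfrak qS/T$ satisfies
\begin{equation}\label{dI}
[\mathcal I]=O\big(\rho v^2/b+\rho^2v\ell/b^2\big).
\end{equation}
We shall also use the identity
\begin{equation}\label{level}
b-\bar b\log(b/\bar b)=\cE+(b-D),\qquad\text{where } b-D\asymp\phi^2.
\end{equation}
Its left side is at least $\bar b$, with equality only at $b=\bar b$.

\emph{One regular passage.} Assume inductively that $\cE$ stays within $d\bar b/2$ of $\cE_k$ in the zone. The increments of $b$ are $o(b)$, so \eqref{level} keeps $b$ above $(1+c)\bar b$. It also gives $b\ge\cE+c\phi^2$ and $D>0$, whence $\phi^2\le Cb$. By \eqref{dphi}, $\phi$ is monotone in the zone, with increments of order $v$. Outside the zone $[\vartheta]=T\Omega+o(v)$. Summing over the passage, we get
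\begin{equation}\label{sums}
\sum\frac1b\le\frac C{v\sqrt{\cE_k}},\qquad
\sum\frac1{b^2}\le\frac C{v\,\cE_k^{3/2}},\qquad
\sum\frac{|\phi|}b\le\frac{C|\log\rho|}v,\qquad
\sum_{\text{zone}}\ell\le\frac{C\phi_0|\log\phi_0|}v .
\end{equation}
So the total variation of $\bar b$ over the passage is at most $\bar b$ times a positive power of $\rho$. By \eqref{dE}, $\cE$ varies in the zone by at most $(C\phi_0|\log\phi_0|+o(1))\bar b$. This closes the induction if $\phi_0$ is small.

Outside the zone, $[D]=\rho\{D,S+T\bar f_2\}+o(\rho)$, and the sum of these increments is a Riemann sum in $\vartheta$. The mean of the bracket over $\vartheta$ is $T(\dot D+o(1))$, where $\dot D$ is the secular velocity. The zone contributes only $O(\phi_0|\log\phi_0|)$ to this mean, since the singular part of the bracket is a multiple of $\partial_\vartheta\log b$. Finally, the values of $\log b$ at the two ends of the zone differ by $O(\phi_0)$. Therefore
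\[
\cE_{k+1}-\cE_k=\frac{2\pi\rho}{A|\Omega|}\Big(\dot D(z^\dagger,w^\dagger)+O\big(\phi_0|\log\phi_0|+\sqrt\delta\big)+o(1)\Big).
\]
The main term is $-\varsigma\bar b$ for a constant $\varsigma>0$. We take $d=\min(\varsigma,1)/10$.

\emph{All regular passages.} There are $O(\delta v/\rho)$ of them, and by \eqref{sums} the sums over all their steps satisfy
\[
\sum1/b=O(\sqrt\delta/\rho),\qquad \sum\rho^2\ell/b^2=O\big(\sqrt{\rho v}\,|\log\rho|\big).
\]
So $(z,w)$ changes by $O(\sqrt\delta)$. By \eqref{dI}, $\Omega^2$ changes by $O(\sqrt\delta\,v^2)$. The function $K_N+K_n$ commutes with $S$ and $\bar f_2$, so it changes by $O(\delta v)$. This controls $\nu_N$ and $\nu_n$.

For the other planets we use concavity, as in \cite{Lochak}. With the $L_j$ corrected as in Lemma~\ref{step}, the function
\[
\sum_{j<N}\big(K_j(L_j)-\nu_j^*L_j\big)+\rho\bar f_2
\]
has derivative $O(\rho v^2+\rho^2/\Delta^2)$, so it changes by $O(\delta v^2)$. The sum has a nondegenerate maximum at the admissible actions. Hence $\nu_j-\nu_j^*=O(\sqrt\delta\,v)$ for $j<N$. This propagates our standing assumptions and proves (a).

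\emph{The final passage.} Now $-C\bar b\le\cE_k\le(1-d)\bar b$. While $b\ge\bar b/3$ and $\cE$ stays within $d\bar b/2$ of $\cE_k$, identity \eqref{level} gives $\phi^2\asymp b$. So $\phi$ keeps the sign opposite to that of $\Omega$, and by \eqref{db} $b$ decreases with increments of order $v\sqrt b$. The bounds \eqref{sums} hold with $\bar b$ in place of $\cE_k$, and the induction on $\cE$ closes as before. Thus $b$ falls below $\bar b/2$, with $|\phi|\asymp\sqrt{\bar b}$.

For $\rho^{3/4}\le b\le\bar b/2$ and $\phi=o(1)$, Lemma~\ref{step} gives
\[
[\phi]=\alpha T\Omega\,(1-\bar b/b)(1+o(1)),\qquad [b]=T\Omega^+\phi^++O(v^2).
\]
So $|\phi|$ increases, and $b$ decreases by at least $cv\sqrt{\bar b}\asymp\rho^{7/10}$ at each step. It follows that $\sum\rho/b=O(\rho^{1/4})$. Hence $\phi$ and $y$ change by $O(\rho^{1/4})$, and $\Omega$ changes by $O(\rho^{1/2}|\log\rho|)=o(v)$. This proves (b).
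\end{proof}

\subsection{Proof of Proposition \ref{first}}

We must avoid the intermediate values $\cE_k\approx\bar b$, and still retain one free parameter. This is why Lemma~\ref{shadow} has three parameters.

The time at which the broken trajectory reaches $D=0$ has nonzero differential with respect to the initial $w$, since near its end the remaining time is $D/|\dot D|$ to first order. So we may take this time as the parameter $\tau\in[\tau_-,\tau_+]$, the interval being as short as the accuracy requires. Restrict $\sigma$ to $[1,\sigma_+]$, where $\sigma_+>1$ and $\bar\tau$ satisfy $\sigma_+\tau_-<\bar\tau<\tau_+$. Then take $\delta$ small.

Let $\cC$ be the closure of the set of parameters whose solution follows its broken trajectory until $D=\delta$. By Lemma~\ref{pass}, for these parameters the first passage which is not regular has number and starting time
\[
\frac{Av}{2\pi\rho}\big(\sigma\tau+O(\delta)+o(1)\big)\qquad\text{and}\qquad\frac1\rho\big(\tau+O(\delta)+o(1)\big).
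\]
Fix $k=\lfloor Av\bar\tau/2\pi\rho\rfloor$. Let $\cC^-\subset\cC$ be the set where some passage of number at most $k$ is not regular. Let $\cC^+\subset\cC$ be the set where all such passages in the layer have $\cE_j\ge(1+2d)\bar b$. The closures of $\cC^-$ and $\cC^+$ are disjoint, because the $\cE_j$ depend continuously on the parameters up to jumps of size $o(\bar b)$. Moreover $\cC^\pm$ contains $\cC\cap\{\tau=\tau_\pm\}$.

By Lemma~\ref{shadow}, $\cC$ separates the faces $\xi=0$ and $\xi=1$. So it is the zero set of a continuous function $F_1$ which is nonpositive on one of these faces and nonnegative on the other. Let $F_2$ be a continuous function equal to $\pm1$ on $\overline{\cC^\pm}\cup\{\tau=\tau_\pm\}$.

The set $\{F_1=F_2=0\}$ contains a continuum joining $\sigma=1$ to $\sigma=\sigma_+$. Otherwise some continuous $F_3$ would have opposite signs on these two faces and no zero on this set, contrary to the Poincar\'e--Miranda theorem. Along the continuum we have $(1+d)\bar b\le\cE_k\le(1+2d)\bar b$. So Lemma~\ref{pass}(b) applies to passage $k+1$. These conclusions have a margin, so we may replace the continuum by a nearby path.

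Along this path $\sigma\tau=\bar\tau+O(\delta)+o(1)$, so $\tau$ varies by a fixed amount. Let $b_i$ be the value of $b$ at the $i$-th step. The first index with $b_i<\rho^{3/4}$ is $(\tau+O(\delta)+o(1))/\rho T$, so it varies by much more than $2$ along the path.

Start from the end where this index is larger, and let $j$ be the preceding index, so that $b_j\ge\rho^{3/4}$ there. Move along the path until, for the first time, $b_i=\rho^{3/4}$ for some $i<j$. Up to that point $b_j$ is continuous. By Lemma~\ref{pass}(b), at that point $i=j-1$ and $b_j<-\rho^{3/4}$. So $b_j$ runs through $[-\rho^{3/4},\rho^{3/4}]$.

Flowing to a short time before the encounter changes $b$ by $O(\rho)$. A subpath then satisfies Definition~\ref{att}. \qed

\section{Close encounters}\label{s:chain}

From here on only finitely many revolutions are needed. The use of deflections as a control goes back to Poincar\'e's solutions of second species; see \cite{BM,Bolotin}. For a collision state $(p,\bv)$, let $U=|\bv-\bv_N|$ and
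\[
\bv_\psi=\bv_N+U\ee^{i\psi}\frac{\bv_N}{|\bv_N|},\qquad E^+(p,U)=\frac12\big(|\bv_N|+U\big)^2-\frac1{|p|}.
\]
The $\bv_\psi$ are the possible outgoing velocities, and $E^+$ is the largest outgoing energy per unit mass. It corresponds to $\psi=0$.

\begin{proposition}\label{eject}
Some attained collision state has $E^+>0$.
\end{proposition}

\begin{lemma}\label{scatter}
Let $(p,\bv)$ be attained. Consider a closed interval of angles $\psi$ on which $\bv_\psi-\bv_N\ne\pm(\bv-\bv_N)$. Then along some subpath, planet $n$ leaves the encounter on the Keplerian orbit issued from $(p,\bv_\psi)$, where $\psi$ runs through this interval. The errors, including the changes in the other ellipses, tend to zero with the accuracy.
\end{lemma}

\begin{proof}
Until $\Delta=\rho^{4/5}$, the velocities are Keplerian up to $O(\rho^{1/5})$, and $b$ changes by $O(\rho|\log\rho|)$. Write the angular momentum of the relative motion at that moment as $\rho\mathsf c$. Along the path, $\mathsf c$ takes arbitrarily large values of both signs.

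Inside the disc $\Delta\le\rho^{4/5}$, the other bodies contribute $O(\Delta)$ to the relative acceleration. They change the relative energy by $o(1)$ and the relative angular momentum by $o(\rho)$. For $\mathsf c$ in a compact subset of $\mathbb R\setminus\{0\}$, the relative velocity is therefore turned by the two-body angle $2\arctan(m_N/U\mathsf c)$, up to a small error. This angle takes every value other than $0$ and $\pm\pi$. The velocity of planet $N$ changes by $O(\kappa)$.

We note also that $q_n-q_N$ turns by about $\pi$ at one end of the path, and by about $-\pi$ at the other. By continuity, some solution of the path has an exact collision.
\end{proof}

Suppose that $-1/2a_N<E^+\le0$. For $\psi=0$ the outgoing conic is tangent to the $N$-th ellipse from outside. For small $\psi\ne0$ it is an ellipse which avoids the first $N-1$ ellipses. It meets the $N$-th transversally, at $p$ and at a second point $p'$, whose displacement from $p$ is asymptotic to a nonzero multiple of $\psi$. Let $\bv'$ and $U'$ be the velocity and the relative speed at $p'$.

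\begin{lemma}\label{next}
If $(p,\bv)$ is attained, then so is $(p',\bv')$ for a dense set of small $\psi$.
\end{lemma}

\begin{proof}
Take the period of planet $N$ as the unit of time. Let $\varrho(\psi)$ be the period of planet $n$. Let $\Theta(\psi)$ be the difference between the signed times that the two planets take along the short arcs from $p$ to $p'$. They collide at $p'$ after $l$ revolutions of planet $n$ exactly when $l\varrho+\Theta\in\mathbb Z$.

None of the analytic functions $l\varrho+\Theta$ is constant. Indeed $\Theta\sim c\psi$ with $c\ne0$, while $\varrho$ is even in $\psi$, and is either analytic at $0$ or tends to infinity there. On a compact interval where $\varrho'\ne0$, only finitely many of these functions have critical points. So every interval contains a subinterval on which none has. On this subinterval, $l\varrho+\Theta$ takes an integer value when $l$ is large.

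For such a $\psi$, the first collision after the departure from $p$ is at $p'$, since a new collision at $p$ would make the motion periodic. The value of $b$ at this first collision changes sign with the variation of $\psi$. Apply Lemma~\ref{scatter} to a very short interval around $\psi$. Up to the next encounter the solutions are regular perturbations of Keplerian ones, for a bounded time. The intermediate value theorem gives the required subpath.
\end{proof}

\begin{proof}[Proof of Proposition \ref{eject}]
Let $E^*$ be the supremum of $E^+$ over attained states. By Proposition~\ref{first}, $E^*>-1/2a_N$. Suppose that $E^*\le0$, and let $\mathcal S$ be the closure of the set of attained pairs $(p,U)$. By Lemma~\ref{next}, near the level $E^+=E^*$ the set $\mathcal S$ is invariant under the moves $(p,U)\mapsto(p',U')$, for all small $\psi$.

Let $E$ be the energy of the outgoing ellipse, and let $r$ be the distance to the Sun. At either intersection point, with $\bv$ now the velocity on this ellipse,
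\[
E^+-E=\frac{(\bv_N\wedge\bv)^2}{|\bv_N|\,|\bv-\bv_N|+\bv_N\cdot(\bv-\bv_N)} .
\]
The quantity $\mathsf s=r|\bv_N\wedge\bv|$ is the same at both points, and $\mathsf s\asymp|\psi|$. Indeed, it is proportional to the slope of the difference of the inverse radii, and a trigonometric polynomial of degree one has opposite slopes at its two zeros.

The denominator equals $2|\bv_N|(|\bv|-|\bv_N|)+O(\psi^2)$, and $|\bv|^2-|\bv_N|^2=2E+1/a_N$ at both points. Hence
\[
E^+(p',U')-E^+(p,U)=\frac{\mathsf s^2}{4E+2/a_N}\Big(\frac1{G(|p'|)}-\frac1{G(|p|)}+O(\psi^2)\Big),\qquad G(r)=\frac{r^2|\bv_N|}{|\bv|+|\bv_N|},
\]
where the two speeds are regarded as functions of $r$. We have
\[
(\log G)'>\frac2r-\frac1{r^2|\bv_N|^2}>0,
\]
because the $N$-th ellipse is nearly circular.

A move thus displaces $p$ by an amount of order $\psi$ and changes $E^+$ by $O(\psi^3)$. By composing many tiny moves, we see that $\mathcal S$ contains a pair with $E^+=E^*$ over every point $p$ of the ellipse. Since $z_N^\dagger\ne0$, we may choose $p$ where $r$ is not critical. One more move, with the right sign of $\psi$, then increases $E^+$. This is a contradiction.
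\end{proof}

\section{Wandering domains: proof of Theorem \ref{main}}\label{s:end}

A hyperbolic osculating orbit does not by itself prevent a return, since other bodies might later catch up with the escaping planet. We deal with this by an adaptation of the convex functions of Graf and Yafaev \cite{Graf,Yafaev}. We now work in $\mathbb R^3$.

Let $x=(x_0,\dots,x_n)$ be the barycentric positions, and put $|x|^2=\rho^{-1}|x_0|^2+\sum m_j|x_j|^2$. For a partition $\cP$ of the bodies into $k$ clusters, let $x^\cP$ be obtained by moving each body to the centre of mass of its cluster. This is an orthogonal projection. For small $\gamma>0$, set
\[
Y=\max_\cP\,(1+\gamma^k)^{1/2}\,|x^\cP|.
\]

\begin{lemma}\label{convex}
There are $\gamma$ and $C$, depending on the $m_j$ but not on $\rho$, such that every solution satisfies $\ddot Y\ge-C/Y^2$ in the sense of distributions.
\end{lemma}

\begin{proof}
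Let $\cP$ realise the maximum. Comparison with the finest partition gives $|x-x^\cP|^2\le\gamma^k|x^\cP|^2$. Merging two clusters whose centres are at distance $r$ lowers $|x^\cP|^2$ by at most $Cr^2$. So maximality also gives $Cr^2\ge\frac14\gamma^{k-1}|x^\cP|^2$.

For small $\gamma$, bodies in different clusters are therefore at distance at least $cY$. It follows that $|\ddot x^\cP|\le C/Y^2$; note that the cluster of the Sun has acceleration $O(\rho/Y^2)$. By the convexity of the norm, $\frac{d^2}{dt^2}|x^\cP|\ge-C/Y^2$. When the maximising partition changes, $\dot Y$ can only jump upwards.
\end{proof}

Consequently $\frac12\dot Y^2-C/Y$ does not decrease while $\dot Y>0$. So if
\begin{equation}\label{escape}
\dot Y>0\qquad\text{and}\qquad\tfrac12\dot Y^2>C/Y
\end{equation}
at some time, then $\dot Y$ stays above a positive constant for the rest of the solution.

Take the attained state of Proposition~\ref{eject}, and a small $\psi\ne0$ allowed by Lemma~\ref{scatter}. The outgoing orbit is a hyperbola which avoids the first $N-1$ ellipses. It does not collide again with planet $N$, because $\Theta(\psi)\ne0$. Fix an accuracy for which these properties persist. This determines $\kappa_0$.

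Now fix $m_n=\kappa<\kappa_0$. Along the subsequent Keplerian motion the first $N$ planets stay bounded, $Y\to\infty$, and $\dot Y$ tends to $\sqrt\kappa$ times the asymptotic speed, up to a factor close to $1$. So \eqref{escape} holds after a time which does not depend on $\rho$, for every partition which is close to maximising. For small $\rho$ the true solution follows this Keplerian motion over that time.

We have obtained a solution which starts in $\cU_\eta$ and, at a time $t_0\le C/\rho$, has planet $n$ on a hyperbolic orbit and satisfies \eqref{escape}. The same holds in a neighbourhood of its state at time $t_0$ in the spatial phase space, with $\dot Y\ge c>0$ at all later times. Shrink this neighbourhood so that $Y$ varies on it by less than $c$, and so that its preimage under the flow at time $t_0$ lies in $\cU_\eta$. It is then a wandering domain, and so is its preimage. Since $Y$ is at most a constant times the diameter of the system, Theorem~\ref{main} is proved. \qed

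\end{document}
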